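\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,fullpage}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\OO}{\mathcal O}
\newcommand{\calC}{\mathcal C}
\newcommand{\calE}{\mathcal E}
\newcommand{\calJ}{\mathcal J}
\newcommand{\calR}{\mathcal R}
\newcommand{\calW}{\mathcal W}
\newcommand{\calX}{\mathcal X}
\newcommand{\calY}{\mathcal Y}
\newcommand{\scrS}{\mathscr S}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Aut}{Aut}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
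\newtheorem{example}[thm]{Example}

\begin{document}
\title[Non-surjective primes and the prime factors of the $j$-invariant]{Non-surjective primes of an elliptic curve and the prime factors of its $j$-invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a non-CM elliptic curve $E/\QQ$, let $c(E)$ be the least bound beyond which its mod $\ell$ representations are surjective. Let $\omega$ be the number of primes dividing the numerator of $j_E-j_0$, where $j_0$ is any rational CM $j$-invariant with $|j_E-j_0|\geq 1$. We bound $c(E)$ in terms of $\omega$ alone, with no dependence on the height or the conductor. Once the height of $j_E$ exceeds a bound depending only on $\omega$, we show that $c(E)\leq\max\{13,2\omega+1\}$. The results are unconditional and effective. They follow from an inequality on non-split Cartan modular curves that is uniform in the level, which we prove by amplifying an interpolation determinant with isogenies.
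\end{abstract}

\maketitle

\section{Introduction}

Consider an elliptic curve $E/\QQ$ without complex multiplication, and write
\[
\rho_{E,\ell}\colon \Gal(\Qbar/\QQ)\to \Aut(E[\ell])\cong\GL_2(\FF_\ell)
\]
for the Galois action on its $\ell$-torsion. By Serre's theorem \cite{Ser72}, there is a least integer $c(E)\geq 1$ such that $\rho_{E,\ell}$ is onto for every prime $\ell>c(E)$. Serre's uniformity question asks whether $c(E)\leq 37$, cf.~\cite{Ser81}. Zywina has proposed the following refinement. Here $\scrS$ is the set of the four pairs $(\ell,j)$, with $\ell\in\{17,37\}$, that come from the non-cuspidal non-CM rational points of $X_0(\ell)$.

\begin{conj}[{\cite[Conjecture~1.1]{Zyw}}]\label{C:main}
For every non-CM $E/\QQ$, the representation $\rho_{E,\ell}$ is surjective whenever $\ell>13$ and $(\ell,j_E)\notin\scrS$.
\end{conj}

We call a prime $\ell$ \emph{exceptional} for $E$ if $\ell>13$, $(\ell,j_E)\notin \scrS$ and $\rho_{E,\ell}$ is not surjective.

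The main theorem of \cite{Zyw} produces, from traces of Frobenius, a finite set $S$ containing every non-surjective prime. The a priori bounds for these primes given there grow with the conductor of $E$ or with the denominator of $j_E$. Our aim is to give a set $S$ that depends only on \emph{how many} primes divide a single integer attached to $E$, however large those primes are.

\subsection*{Notation}
The absolute logarithmic Weil height is denoted by $h(\cdot)$. For the curve $E$ under discussion, we put $h=\max\{16,h(j_E)\}$. Let $\calJ\subseteq\ZZ$ be the set of the thirteen rational CM $j$-invariants; it contains $0$ and $1728$. All implied constants, and the positive constants $c_i$ and $C_i$, are absolute and effectively computable.

\subsection{A bound}

Define $\omega(E)$ to be the least number of distinct primes dividing the numerator of $j_E-j_0$, as $j_0$ runs over the elements of $\calJ$ with $|j_E-j_0|\geq 1$. This last condition discards at most one element of $\calJ$. The next theorem is proved in \S\ref{S:proof bound}.

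\begin{thm}\label{T:bound}
There is a constant $C_1$ with the following property. Let $E/\QQ$ be a non-CM elliptic curve, and put $t=\omega(E)+16$ and
\[
\Phi=\exp\big(C_1(\log t)^2\log\log t\big).
\]
\begin{enumerate}
\item[(i)] We have $c(E)\leq \Phi$.
\item[(ii)] If $h(j_E)>\Phi$, then $c(E)\leq \max\{13,\,2\omega(E)+1\}$.
\end{enumerate}
\end{thm}

The hypothesis of (ii) is mild. For large $h$ it holds as soon as $\omega(E)\leq \exp((\log h)^{1/3})$, while an integer of size $e^h$ normally has about $\log h$ prime factors.

\begin{example}
Let $j_E$ range over the integers $\pm p_1^{e_1}\cdots p_s^{e_s}$, with the primes and the exponents both arbitrary. Outside one effectively computable finite set of $j$-invariants, Theorem~\ref{T:bound} gives $c(E)\leq 13$ when $s\leq 7$, and Serre's bound $c(E)\leq 37$ when $s\leq 19$.
\end{example}

\subsection{Numerators}

An exceptional prime $\ell$ forces the denominator of $j_E$ to be an $\ell$-th power \cite[Theorem~1.5]{Zyw}. This is no constraint when $j_E\in\ZZ$. We show that the numerators of the numbers $j_E-j_0$ are constrained as well: all their prime power factors must be small.

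Let $Q_E$ be the product of the odd primes $q$ for which $v_q(j_E-1728)$ is positive and odd. Up to a factor of $2$, this is the product of the primes $q_1,\ldots,q_d$ on which the algorithm of \cite{Zyw} is built. The following is proved in \S\ref{S:proof numerators}.

\begin{thm}\label{T:numerators}
There are constants $c_1$ and $C_2$ with the following property. Let $\ell$ be exceptional for a non-CM elliptic curve $E/\QQ$, and put
\[
\eta=\exp\Big(-c_1\sqrt{\log h/\log\log h}\,\Big).
\]
\begin{enumerate}
\item[(i)] Let $j_0\in\calJ$. If $n\geq 1$ divides the numerator of $j_E-j_0$ and has $s$ distinct prime factors, then
\[
\log n\leq\Big(\frac{2s}{\ell-2}+C_2\sqrt{s}\,\eta\Big)h.
\]
\item[(ii)] We have $\displaystyle \log Q_E\leq \Big(\frac{1}{\ell-4}+C_2\,\eta\Big)h$.
\end{enumerate}
\end{thm}

The point is that $\eta$ does not depend on $\ell$ and tends to $0$ as $h$ grows. Since exceptional primes are at least $17$, we obtain the following at once.

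\begin{cor}\label{C:conjecture}
There is a constant $C_3$ such that Conjecture~\ref{C:main} holds for every non-CM $E/\QQ$ with $h\geq C_3$ that satisfies either of these conditions:
\begin{itemize}
\item for some $j_0\in\calJ$, the numerator of $j_E-j_0$ is divisible by a prime power at least $e^{h/7}$,
\item $Q_E\geq e^{h/12}$.
\end{itemize}
\end{cor}

\begin{remark}
We do not prove Conjecture~\ref{C:main}, nor an absolute bound for $c(E)$. If all thirteen numerators are products of very small prime powers and $Q_E$ is also very small, then our results do not improve on the bounds recalled below.
\end{remark}

\subsection{Earlier work}

Kraus \cite{Kra95} and Cojocaru \cite{Coj05} bounded $c(E)$ by $N_E^{1+o(1)}$, where $N_E$ is the conductor. Zywina \cite[Theorem~1.10]{Zyw} obtained $\max\{37,N_E^{1/2}\}$ in the absence of multiplicative reduction. Under GRH there are bounds logarithmic in $N_E$, cf.~\cite{Ser81,MayleWang,CS}. Masser and W\"ustholz \cite{MW93} bounded $c(E)$ by a power of $h$, and $c(E)\ll h$ follows from work of Le~Fourn \cite{LF16}; see \cite{FL,Fur} for sharper constants. Each of these bounds tends to infinity along any infinite set of $j$-invariants with $\omega(E)$ fixed.

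Turcas \cite{Tur} has deduced an ineffective uniform bound from the Bombieri--Lang conjecture. He mentions a preprint of Hamada that proposes a deduction from a form of the $abc$ conjecture. He also reports an announcement by Alp\"oge, with proofs omitted, that includes the Bombieri--Lang conjecture and the bound $c(E)\leq 2^{2^{161}}$, cf.~\cite[\S1.4]{Tur}. We use none of this. The announced bound would supersede Theorem~\ref{T:bound}(i). It does not address the primes $17\leq\ell\leq 2^{2^{161}}$, for which Theorem~\ref{T:bound}(ii), Theorem~\ref{T:numerators} and Corollary~\ref{C:conjecture} give effective information.

For a \emph{fixed} $\ell$, inequalities like those of Theorem~\ref{T:numerators} are instances of Weil's decomposition theorem in the form given by Bombieri \cite{Bom83}, with an error term that depends on the modular curve. They arise because the fibre above a CM $j$-invariant breaks into many small Galois orbits. The difficulty is to treat all $\ell$ at once.

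In \S\ref{S:determinant} we prove an inequality in the spirit of Mumford's \cite{Mum65} in which the level costs only $O(\log\ell)$, using an interpolation determinant as in Laurent's work \cite{Lau94}. Applied directly, it fails when $\ell$ lies between about $h/\log h$ and $h$. In \S\ref{S:amplify} we cover this range by applying it to many curves isogenous to $E$ simultaneously, with weights taken from Soundararajan's resonance method \cite{Sou08}. As in the work of Bilu and Parent \cite{BP11}, still larger primes are excluded by isogeny estimates.

\section{The curve $Y$}\label{S:Y}

Fix a prime $\ell>13$. A \emph{structure} on an elliptic curve $E'$ over an algebraically closed field of characteristic $0$ is a non-split Cartan subgroup of $\Aut(E'[\ell])$. The number of structures is
\[
\mu:=\ell(\ell-1)/2.
\]
An isogeny of degree prime to $\ell$ carries structures to structures, and $-1$ fixes each of them. We will need the following known results.

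\begin{prop}\label{P:known}
Suppose that $\ell$ is exceptional for a non-CM curve $E/\QQ$.
\begin{enumerate}
\item[(i)] There is a structure $\calC_E$ on $E_{\Qbar}$ that is fixed by $\Gal(\Qbar/\QQ)$.
\item[(ii)] We have $\ell\ll h$.
\end{enumerate}
\end{prop}
\begin{proof}
Part (i) says that the image of $\rho_{E,\ell}$ normalizes a non-split Cartan subgroup. This combines theorems of Serre \cite{Ser72,Ser81}, Mazur \cite{Maz78} and Bilu, Parent and Rebolledo \cite{BPR13}; see \cite[Proposition~2.1]{Zyw}. For such a prime, \cite[Theorem~5.2]{LF16} gives $\ell\ll\max\{1,h_{\mathcal F}(E)\}$, where $h_{\mathcal F}$ is the stable Faltings height; see also \cite[Theorem~4.1]{FL}. Finally, $h_{\mathcal F}(E)\leq h(j_E)/12+O(1)$, cf.~\cite[\S2.2]{Fur}.
\end{proof}

Let $\calE_\lambda\colon y^2=x(x-1)(x-\lambda)$ be the Legendre family over $U=\PP^1_\QQ-\{0,1,\infty\}$. Its $j$-invariant is
\[
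j(\lambda)=\frac{256(\lambda^2-\lambda+1)^3}{\lambda^2(1-\lambda)^2}.
\]
Let $\lambda\colon Y\to U$ be the finite \'etale cover of degree $\mu$, defined over $\QQ$, whose fibres are the sets of structures on the curves $\calE_\lambda$. The geometric monodromy group of $\calE[\ell]$ is $\SL_2(\FF_\ell)$, which is transitive on structures. So $Y$ is geometrically connected. For $z\in Y(\Qbar)$, we write
\[
h(z):=h(\lambda(z))=\tfrac16 h\big(j(\lambda(z))\big)+O(1).
\]

A point of $Y$ \emph{represents} a pair $(E',\calC)$ if the corresponding Legendre curve with its structure is isomorphic to $(E',\calC)$. Every pair is represented by at least one and at most six points. If $j_{E'}\neq 0,1728$, there is exactly one such point above each of the six solutions of $j(\lambda)=j_{E'}$.

Let $\tau$ belong to the group of order $6$ generated by $\lambda\mapsto 1-\lambda$ and $\lambda\mapsto 1/\lambda$. Reordering the points of order $2$ identifies $\calE_{\tau(\lambda)}$ with a quadratic twist of $\calE_\lambda$. So $\tau$ lifts to an automorphism of $Y$, also written $\tau$, that does not change the pair represented by a point.

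\begin{lemma}\label{L:split}
There is an absolute, effectively computable integer $\nu\geq 1$ with the following property. Let $p$ be a prime, $\lambda_0\in U(\Qbar_p)$, and $m\geq 1$ an odd integer. Then $\calE[m]$ is constant up to sign over the open disc
\[
|\lambda-\lambda_0|_p<|2^\nu m^2|_p\min\{|\lambda_0|_p,|1-\lambda_0|_p\}.
\]
That is, the cover classifying bases of $\calE_\lambda[m]$ up to sign splits completely over this disc.
\end{lemma}
\begin{proof}
We drop the subscript $p$.

\noindent$\bullet$ Suppose that $|j(\lambda_0)|>1$. Then $\lambda_0$ reduces to $0$, $1$ or $\infty$, so $|\lambda_0-\zeta|=\max\{1,|\lambda_0|\}$ for each root $\zeta$ of $\lambda^2-\lambda+1$. On the disc, every linear factor of $j(\lambda)$ therefore varies by a relative amount less than $|m|^2$, and so does $j(\lambda)$. The Tate parameter $q$ is an isometric function of $1/j$, so $|q(\lambda)/q(\lambda_0)-1|<|m|^2$. The binomial series for $(1+T)^{1/m}$ converges when $|T|<|m|^2$. Hence $q$ has an analytic $m$-th root on the disc, and the $m$-torsion of the Tate curve is constant there. The family $\calE$ is a quadratic twist of this Tate curve.

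\noindent$\bullet$ Suppose that $|j(\lambda_0)|\leq 1$. Choose a change of variables, with $x=u^2x'+r$, that takes $\calE_{\lambda_0}$ to a Weierstrass model with good reduction. Applied to $\calE_\lambda$, it gives the same equation with the extra term $(\lambda-\lambda_0)u^{-6}x(x-1)$.

If $p$ is odd, then $\lambda_0$ and $1-\lambda_0$ are units, and we take $u=1$ and $r=0$. If $p=2$, then $|\lambda_0|$ and $|1-\lambda_0|$ lie between $|2|^4$ and $|2|^{-4}$, and $|u|^{12}=|16\lambda_0^2(1-\lambda_0)^2|$. Also $|4r/u^2|\leq 1$, since $-r/u^2$ is the abscissa of a point of order $2$ on an integral model. In both cases the extra term, as a polynomial in $x'$, has coefficients bounded by $|\lambda-\lambda_0|\,|2|^{-O(1)}$.

Take $\nu$ large enough, and let $T$ be a linear coordinate centred at $\lambda_0$ that identifies our disc with the open unit disc. We obtain an elliptic curve $\calE$ over $R=\OO_K[[T]]$ whose equation is constant modulo $m^2T$. Here $K/\QQ_p$ is a finite extension over which the data above and the $m$-torsion of $\calE_{\lambda_0}$ are defined.

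A point $P_0\in\calE_{\lambda_0}[m]$ gives a point of $\calE(R/m^2TR)$ killed by $m$. By smoothness and completeness it lifts to some $P\in\calE(R)$, and $mP$ lies in the formal group $\widehat{\calE}(m^2TR)$. Write multiplication by $m$ in the formal group as $mX+X^2g(X)$. For $b\in R$, the equation $[m](mW)=m^2Tb$ becomes $W+W^2g(mW)=Tb$, which has a solution $W\in TR$ by Hensel's lemma. So $mP=mP'$ for some $P'\in\widehat\calE(TR)$, and $P-P'$ is an $m$-torsion section through $P_0$. Therefore $\calE[m]$ is constant over the disc.
\end{proof}

Let $F$ be a number field. For a place $w$ of $F$, let $|\cdot|_w$ extend the usual real or $p$-adic absolute value, and put $n_w=[F_w:\QQ_w]/[F:\QQ]$. Set $\kappa_w=|2^\nu\ell^2|_w$ if $w$ is finite, and $\kappa_w=1$ otherwise. For $z\in Y(F)$, define
\[
r_w(z)=\kappa_w\min\{|\lambda(z)|_w,|1-\lambda(z)|_w\}.
\]
The cover $Y\to U$ splits over the open $w$-adic disc of centre $\lambda(z)$ and radius $r_w(z)$. This is Lemma~\ref{L:split} for finite $w$, and holds by simple connectedness for infinite $w$. The component containing $z$ is the \emph{sheet} through $z$. By the product formula,
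\begin{equation}\label{E:radii}
\sum_w n_w\log\frac1{r_w(z)}=\log(2^\nu\ell^2)+\sum_w n_w\log\max\{|\lambda(z)|_w,|1-\lambda(z)|_w\}\leq h(z)+\log(2^{\nu+1}\ell^2).
\end{equation}

For a finite place $w$ and distinct points $x,y\in Y(F)$, define
\[
\delta_w(x,y)=\log\frac{r_w(y)}{|\lambda(x)-\lambda(y)|_w}
\]
if $x$ lies on the sheet through $y$, and $\delta_w(x,y)=0$ otherwise. In the first case $\delta_w(x,y)>0$, $r_w(x)=r_w(y)$, and the sheets through $x$ and $y$ coincide. The value is unchanged when $F$ is enlarged. The maps $\lambda\mapsto1-\lambda$ and $\lambda\mapsto1/\lambda$ send the disc attached to a point onto the disc attached to its image, scaling all distances by one factor. Hence
\begin{equation}\label{E:invariance}
\delta_w(\tau x,\tau y)=\delta_w(x,y)
\end{equation}
for each of the six automorphisms $\tau$.

\section{A determinant inequality}\label{S:determinant}

The next proposition limits how close two weighted sets of points of $Y$ can be.

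\begin{prop}\label{P:determinant}
Let $\calX$ and $\calY$ be disjoint non-empty finite subsets of $Y(F)$, and give each $z\in\calX\cup\calY$ a real weight $m(z)>0$. Let $\calW$ be a finite set of finite places of $F$, and for each $w\in\calW$ let $\pi_w\colon\calX\to\calY$ be any map. Then
\begin{multline*}
\sum_{w\in\calW}n_w\sum_{x\in\calX}m(x)\,m(\pi_wx)\,\delta_w(x,\pi_wx)\\
\leq\frac12\sum_z m(z)^2\big(h(z)+\log(2^{\nu+1}\ell^2)\big)+\frac1\mu\Big(\sum_z m(z)\Big)\Big(\sum_z m(z)\big(h(z)+\log2\big)\Big),
\end{multline*}
where $z$ runs over $\calX\cup\calY$.
\end{prop}
\begin{proof}
Let $X$ be the smooth projective model of $Y$, and $g_X$ its genus. The integral closure of $\QQ[\lambda]$ in $\QQ(X)$ has a $\QQ[\lambda]$-basis $f_1,\ldots,f_\mu$, which we may take integral over $\ZZ[\lambda]$. There is an integer $k_0\geq0$ such that, for all $k\geq0$, the space $H^0(X,k\lambda^*(\infty))$ lies in the span of the functions
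\begin{equation}\label{E:functions}
f_a\lambda^b\qquad(1\leq a\leq\mu,\ 0\leq b\leq k+k_0).
\end{equation}
Indeed, the coefficient of $f_a$ in a function $f$ is the trace of $ff_a^*$, where $(f_a^*)$ is the dual basis. For $f$ in this space, that trace is a polynomial whose degree exceeds $k$ by a bounded amount.

Let $N$ be a large integer. Put $M_z=\lfloor Nm(z)\rfloor$ and $n=\sum_zM_z$, and let $k$ be the least integer with $k\mu\geq n+2g_X-1$. To a function $f$, attach the first $M_z$ coefficients of its expansion at $z$ in the local parameter $\lambda-\lambda(z)$, for every $z$. By Riemann--Roch, this maps $H^0(X_F,k\lambda^*(\infty))$ onto $F^n$. We can therefore choose $n$ of the functions \eqref{E:functions} so that the resulting $n\times n$ matrix has determinant $\Delta\in F^\times$. Its columns are indexed by the functions, and it has $M_z$ rows for each $z$.

Take any place $w$. Put $\epsilon_w=2$ if $w$ is infinite and $\epsilon_w=1$ otherwise. On the sheet through $z$, we have $|\lambda|_w\leq\epsilon_w\max\{1,|\lambda(z)|_w\}$. By integrality, $|f_a|_w\leq K_w$ on all our sheets, where $K_w\geq1$ is independent of $N$ and equals $1$ for almost all $w$. Each function \eqref{E:functions} is thus bounded on the sheet through $z$ by
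\[
V_w(z):=K_w\big(\epsilon_w\max\{1,|\lambda(z)|_w\}\big)^{k+k_0}.
\]
By Cauchy's inequality, its coefficient of order $i$ at $z$ is at most $V_w(z)r_w(z)^{-i}$. Therefore
\begin{equation}\label{E:local}
\log|\Delta|_w\leq\sum_z\Big(M_z\log V_w(z)+\frac{M_z(M_z-1)}2\log\frac1{r_w(z)}\Big)+(\epsilon_w-1)\log n!.
\end{equation}

Now suppose that $w\in\calW$. Take $x\in\calX$ for which $y=\pi_wx$ satisfies $\delta_w(x,y)>0$, and put $T=\lambda-\lambda(y)$. On the common sheet, write each column function as $f=f_0+T^{M_y}g$, with $f_0$ a polynomial in $T$ of degree less than $M_y$. Since $w$ is finite, $|g|_w\leq V_w(x)r_w(y)^{-M_y}$ on the sheet.

The coefficients of $f_0$ are the entries in the rows of $y$. So row operations replace $f$ by $T^{M_y}g$ in the rows of $x$. The first $M_x$ coefficients of $T^{M_y}g$ at $x$ are obtained from those of $g$ by a triangular matrix, the same for every column, with diagonal entries $T(x)^{M_y}$. We may thus use $g$ in the rows of $x$, after extracting the factor $T(x)^{M_xM_y}$ from $\Delta$. The rows belonging to $\calY$ are never altered, so this can be done for all such $x$. It follows that \eqref{E:local} remains true with
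\[
\sum_{x\in\calX}M_xM_{\pi_wx}\,\delta_w(x,\pi_wx)
\]
subtracted from its right-hand side.

Multiply these bounds by $n_w$, sum over $w$, and use the product formula for $\Delta$ together with \eqref{E:radii}. Then divide by $N^2$ and let $N\to\infty$. We have $M_z/N\to m(z)$ and $(k+k_0)/N\to\mu^{-1}\sum_zm(z)$, while the terms involving $K_w$ and $\log n!$ disappear. This gives the stated inequality.
\end{proof}

\section{Proximity to CM points}\label{S:CM}

In this section and the next, $\ell$ is exceptional for a non-CM curve $E/\QQ$. In particular $\log\ell\ll h$. Fix a point $x_E\in Y(\Qbar)$ representing $(E,\calC_E)$, and put $\lambda_E=\lambda(x_E)$.

Fix $j_0\in\calJ$ and a curve $E_0/\QQ$ with this $j$-invariant. Its geometric endomorphism ring $\OO$ is an imaginary quadratic order of class number one. With $e=|\OO^\times|/2$, we have
\begin{equation}\label{E:roots}
j(\lambda)-j_0=\frac{256}{\lambda^2(1-\lambda)^2}\prod_{\lambda_0}(\lambda-\lambda_0)^e,
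\end{equation}
where $\lambda_0$ runs over the $6/e$ distinct solutions of $j(\lambda_0)=j_0$. Let $Y_0\subseteq Y(\Qbar)$ be the set of points above these solutions. We take $F$ to be Galois over $\QQ$ and large enough that all the points of $Y(\Qbar)$ we use are defined over it.

Let $\theta\in\OO$ be a square root of the discriminant of $\OO$. It acts on $E_0[\ell]$ as a non-zero endomorphism of trace $0$, since $\theta\notin\ell\OO$. Define
\[
\Gamma=\{g\in\Aut(E_0[\ell]):g\theta g^{-1}=\pm\theta\}.
\]
This group contains $(\OO/\ell\OO)^\times$ and the image of $\rho_{E_0,\ell}$. It acts by conjugation on the structures of $E_0$.

\begin{lemma}\label{L:orbits}
Every $\Gamma$-orbit of structures has at most $\ell+1$ elements.
\end{lemma}
\begin{proof}
The centralizer of $\theta$ is $\FF_\ell[\theta]^\times$, so the image of $\Gamma$ in $\PGL_2(\FF_\ell)$ has order at most $2(\ell+1)$. It suffices to show that every structure is fixed by a non-scalar $g\in\Gamma$. Write the structure as $\FF_\ell[\gamma]^\times$, where $\gamma$ has trace $0$ and no eigenvector. If $\theta$ is proportional to $\gamma$, take $g=\gamma$. Otherwise, take $g=\gamma\theta-\theta\gamma\neq0$. It anticommutes with $\gamma$ and $\theta$, because $\gamma^2$ and $\theta^2$ are scalars. Its kernel is stable under $\gamma$, so $g$ is invertible. It is non-scalar since it has trace $0$.
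\end{proof}

For a prime $p$ and a place $w\mid p$ of $F$, define
\[
\delta_p=\max_{y\in Y_0}\delta_w(x_E,y).
\]

\begin{lemma}\label{L:delta}
\begin{enumerate}
\item[(i)] The number $\delta_p$ is independent of $w$. There is a $\Gamma$-orbit $Z_p$ such that, for each $w\mid p$, the maximum is attained at a point representing $(E_0,\calC)$ with $\calC\in Z_p$.
\item[(ii)] There is an absolute, effectively computable integer $b_0\geq1$ such that, whenever $|j_E-j_0|_p<1$,
\[
\delta_p\geq\frac1e\log\frac1{|j_E-j_0|_p}-\log\frac1{|b_0\ell^2|_p}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $y\in Y_0$ represents $(E_0,\calC)$, and take $\sigma\in\Gal(F/\QQ)$. By Proposition~\ref{P:known}(i), $\sigma x_E$ again represents $(E,\calC_E)$. So $\tau\sigma x_E=x_E$ for one of the six automorphisms $\tau$. By \eqref{E:invariance},
\[
\delta_w(x_E,y)=\delta_{\sigma w}(\sigma x_E,\sigma y)=\delta_{\sigma w}(x_E,\tau\sigma y).
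\]
The point $\tau\sigma y$ represents $E_0$ with a Galois conjugate of $\calC$, and this conjugate lies in the $\Gamma$-orbit of $\calC$. Part (i) follows since $\Gal(F/\QQ)$ is transitive on the places above $p$.

In (ii) we have $|j_E|_p\leq1$. So $\lambda_E$, $1-\lambda_E$, and each $\lambda_0$ and $1-\lambda_0$, are $w$-adic units if $p$ is odd, and have bounded valuation if $p=2$. Let $\lambda_0$ be a solution nearest to $\lambda_E$. Any other solution $\lambda_0'$ satisfies $|\lambda_E-\lambda_0'|_w\geq|\lambda_0-\lambda_0'|_w$, and these differences belong to a fixed finite set of non-zero algebraic numbers. By \eqref{E:roots}, we can choose $b_0$ so that
\[
\frac{|\lambda_E-\lambda_0|_w}{\kappa_w\min\{|\lambda_0|_w,|1-\lambda_0|_w\}}\leq\frac{|j_E-j_0|_p^{1/e}}{|b_0\ell^2|_p}.
\]
If the right-hand side is at least $1$, there is nothing to prove. Otherwise $x_E$ lies on the sheet through some point above $\lambda_0$, and (ii) follows.
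\end{proof}

The orbit $Z_p$ will in general vary with $p$. For the primes dividing $Q_E$, we can say where it lies.

\begin{lemma}\label{L:elliptic}
Suppose that $j_0=1728$, so that $\OO=\ZZ[i]$. Let $Z^*$ be the set of structures on $E_0$ fixed by $i$. Then $Z^*$ is $\Gamma$-stable and $|Z^*|\leq(\ell+3)/2$. If $p\mid Q_E$ and $p\nmid6\ell$, then $\delta_p>0$ and $Z_p\subseteq Z^*$.
\end{lemma}
\begin{proof}
The set is $\Gamma$-stable since $\Gamma$ conjugates $i$ to $\pm i$. The ratio $|Z^*|/\mu$ is the proportion of the conjugacy class of $i$ that lies in the normalizer of a given non-split Cartan subgroup. The class has at least $\ell(\ell-1)$ elements. At most $2$ of them lie in the Cartan subgroup, and the other coset has only $\ell+1$ elements of determinant $1$. So $|Z^*|\leq(\ell+3)/2$.

Take $p$ as in the statement and $w\mid p$. The solutions of $j(\lambda_0)=1728$ are $-1$, $2$ and $1/2$, which are distinct modulo $p$. By \eqref{E:roots}, $\lambda_E$ is congruent to exactly one of them, say $\lambda_0$, and $v_p(\lambda_E-\lambda_0)=v_p(j_E-1728)/2$. Since $\kappa_w=1$, the point $x_E$ lies on the sheet through a unique $y\in Y_0$. In particular $\delta_p>0$.

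The valuation of $\lambda_E-\lambda_0$ is not an integer, so some $\sigma$ in the inertia group at $w$ moves $\lambda_E$. As $\sigma\lambda_E$ is still congruent to $\lambda_0$, we have $\sigma x_E=\tau x_E$, where $\tau$ comes from the involution fixing $\lambda_0$. This point lies on the sheets through both $\sigma y$ and $\tau y$, so $\sigma y=\tau y$. But $\sigma y=y$, because $\calE_{\lambda_0}/\QQ$ has good reduction at $p\neq\ell$. Thus $\tau y=y$.

On the fibre above $\lambda_0$, the map $\tau$ is induced by an automorphism of $\calE_{\lambda_0}$ that permutes the points of order $2$ non-trivially. This automorphism is $\pm i$, so the structure of $y$ lies in $Z^*$.
\end{proof}

For the rest of this section and the next, fix a finite set of primes $\Sigma$ and a non-empty $\Gamma$-stable set $Z$ of structures that contains $Z_p$ for all $p\in\Sigma$. We wish to bound
\[
\Lambda:=\sum_{p\in\Sigma}\delta_p.
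\]
For each place $w$ above a prime $p\in\Sigma$, choose $y_w\in Y_0$ that represents $E_0$ with a structure in $Z$ and satisfies $\delta_w(x_E,y_w)=\delta_p$.

\begin{prop}\label{P:direct}
We have $\displaystyle e\Lambda\leq\frac{|Z|}{\mu}\,h+O\big(\sqrt{|Z|\,h\log\ell}\,\big)$.
\end{prop}
\begin{proof}
Let $\calX=\{x_E\}$, with a weight $u>0$. Let $\calY$ be the set of points representing $(E_0,\calC)$ with $\calC\in Z$, each with weight $1$. Since $Z$ is stable under $\OO^\times$, there are exactly $|Z|$ such points above each $\lambda_0$. So $|\calY|=6|Z|/e\leq6\mu$. These points have height $O(1)$, while $h(x_E)=h/6+O(1)$. Proposition~\ref{P:determinant}, with $\pi_wx_E=y_w$, gives
\[
u\Lambda\leq u\,\frac{|Z|}{e\mu}\,h+O\big(u^2h+u+|Z|\log\ell\big).
\]
Now take $u=(|Z|\log\ell/h)^{1/2}$.
\end{proof}

\section{Amplification}\label{S:amplify}

When $|Z|$, $\ell$ and $h$ have the same order of magnitude, the error term in Proposition~\ref{P:direct} exceeds $h$. The next estimate saves more than any power of $\log\ell$. The reason is that the quotients of $E$ by distinct cyclic subgroups are pairwise non-isomorphic, whereas many of the corresponding quotients of $E_0$ coincide.

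\begin{prop}\label{P:amplified}
There are constants $c_2$ and $C_4$ such that, if $\ell\geq C_4$ and $|Z|\leq2\ell^{5/4}$, then
\[
\Lambda\ll\sqrt{|Z|\,h}\,\exp\Big(-c_2\sqrt{\log\ell/\log\log\ell}\,\Big)+h\,\ell^{-1/4}+(\log\ell)^3.
\]
\end{prop}

We assume throughout this section that $\ell$ is large.

\subsection{The weights}

Put $M=\ell^{1/4}$ and $L=c_0\sqrt{\log\ell\log\log\ell}$, with a small constant $c_0$ to be fixed shortly. Let $\calR$ be the set of primes $r\in[L^2,L^4]$ that split in $\OO$, and let $P$ be their product. Then $P$ is prime to $2\ell$ and to the discriminant of $\OO$, and $\log P\ll L^4\ll(\log\ell)^3$. For $r\in\calR$, define
\[
\alpha_r=\frac{L}{r\log r}.
\]
Mertens' theorem in progressions, for finitely many fixed moduli, gives $\sum_{r\in\calR}1/r\asymp1$. Hence $\sum_r\alpha_r\asymp L/\log L$ and
\[
\sum_{r\in\calR}\big(2\alpha_r+(r+3)\alpha_r^2\big)\log r\ll L+\frac{L^2}{\log L}\ll c_0^2\log\ell.
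\]
We fix $c_0$ so small that
\begin{equation}\label{E:mean}
\sum_{r\in\calR}\big(2\alpha_r+(r+3)\alpha_r^2\big)\log r\leq\tfrac12\log M.
\end{equation}

For $f\mid P$, put
\[
a(f)=\prod_{r\mid f}\alpha_r\qquad\text{and}\qquad b(f)=a(f)\prod_{r\mid P/f}(1+2\alpha_r).
\]
Define also
\[
A=\prod_{r\in\calR}\big(1+(r+1)\alpha_r^2\big)\qquad\text{and}\qquad B=\prod_{r\in\calR}\big((1+2\alpha_r)^2+(r-1)\alpha_r^2\big).
\]
We have $\alpha_r\leq1$ and $(r+1)\alpha_r^2\leq1$. So the factor of $B/A$ at $r$ is at least $1+2\alpha_r\geq\exp(\alpha_r)$, and
\begin{equation}\label{E:gain}
\log(B/A)\geq\sum_{r\in\calR}\alpha_r\gg\sqrt{\log\ell/\log\log\ell}.
\end{equation}

\subsection{The points}

For each cyclic subgroup $G\subseteq E[P]$ with $|G|\leq M$, choose a point $x_G$ that represents $E/G$ with the image of $\calC_E$, and put $a(x_G)=a(|G|)$. Let $\calX$ be the set of these points. They are distinct since $E$ is non-CM.

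For $r\in\calR$, exactly two of the $r+1$ lines in $E_0[r]$ are stable under $\OO$. Call a cyclic subgroup of $E_0[P]$ \emph{free} if it contains none of these lines. There are $\prod_{r\mid f}(r-1)$ free subgroups of order $f$. Let $\calY$ be the set of all points that represent $E_0/G'$ with the image of a structure in $Z$, for some free $G'$ with $|G'|\leq M$. For such a point $y$, put $b(y)=b(|G'|)$. This is well defined, because the endomorphism ring of $E_0/G'$ is the order of index $|G'|$ in $\OO$.

The points of $\calY$ are CM, so $\calX$ and $\calY$ are disjoint. Each pair has at most six representatives, so $|\calX|\ll M^2$, $|\calY|\ll|Z|M^2$, and
\begin{equation}\label{E:squares}
\sum_{x\in\calX}a(x)^2\leq A,\qquad\sum_{y\in\calY}b(y)^2\leq6|Z|B.
\end{equation}
By Cauchy--Schwarz,
\begin{equation}\label{E:sums}
\sum_{x\in\calX}a(x)\ll M\sqrt A,\qquad\sum_{y\in\calY}b(y)\ll|Z|M\sqrt B.
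\end{equation}
An isogeny of degree $n$ changes the height of the $j$-invariant by at most $12\log n+O(1)$, cf.~\cite[Theorem~1.1]{Paz19}. Therefore
\begin{equation}\label{E:heights}
h(x)\ll h\quad(x\in\calX),\qquad h(y)\ll\log\ell\quad(y\in\calY).
\end{equation}

\begin{lemma}\label{L:matching}
Let $p\in\Sigma$, and suppose that $\delta_p':=\delta_p+\log|2^\nu\ell^2P^2|_p$ is positive. For each $w\mid p$, there is a map $\pi_w\colon\calX\to\calY$ such that $\delta_w(x,\pi_wx)\geq\delta_p'$ for all $x\in\calX$, and
\[
\sum_{x\in\calX}a(x)\,b(\pi_wx)\geq B/2.
\]
\end{lemma}
\begin{proof}
Put $\lambda_0=\lambda(y_w)$. Identify $\calE_{\lambda_0}$ with $E_0$ and $\calE_{\lambda_E}$ with $E$, so that $y_w$ corresponds to a structure $\calC\in Z$. Let $D$ be the open disc of centre $\lambda_0$ and radius $r_w(y_w)|P|_p^2$. Let $T$ be a linear coordinate centred at $\lambda_0$ that identifies $D$ with the open unit disc. Then
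\begin{equation}\label{E:T}
|T(\lambda_E)|_w=\kappa_w\exp(-\delta_p')<\kappa_w,
\end{equation}
so $\lambda_E\in D$. By Lemma~\ref{L:split}, $\calE[\ell P]$ is constant up to sign over $D$. This gives an order-preserving bijection $G\mapsto G_0$ between the cyclic subgroups of $E[P]$ and those of $E_0[P]$. It also matches $\calC_E$ with $\calC$, since $x_E$ lies on the sheet through $y_w$.

Take $G$ with $|G|\leq M$, and form the quotient family $\calE/G$ over $D$, with its structure. Its $2$-torsion is constant because $|G|$ is odd. Each ordering of its points of order $2$ therefore defines an analytic map $\varphi\colon D\to Y$, and one of the orderings gives $\varphi(\lambda_E)=x_G$. Define $\pi_wx_G=\varphi(\lambda_0)$.

The function $g=\lambda\circ\varphi$ omits the values $0$ and $1$. In a power series without zeros on the open unit disc, no coefficient is larger than the constant term. Applying this to $g$ and $1-g$, viewed as series in $T$, we get
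\[
|g(T)-g(0)|_w\leq|T|_w\min\{|g(0)|_w,|1-g(0)|_w\}.
\]
So $\varphi$ maps the connected disc $|T|_w<\kappa_w$ into the sheet through $\pi_wx_G$. By \eqref{E:T}, we have $\delta_w(x_G,\pi_wx_G)\geq\delta_p'$.

We next check that $\pi_wx_G\in\calY$. This point represents $E_0/G_0$ with the image of $\calC$. Write $G_0=G_1\times G_2$, where $G_1$ is stable under $\OO$ and $G_2$ is free. Since $\OO$ has class number one, $G_1$ is the kernel of some $\beta\in\OO$. The degree of $\beta$ is prime to $\ell|G_2|$, so $\beta(G_2)$ is free of order $|G_2|$, and $\beta\calC\beta^{-1}\in Z$ by $\Gamma$-stability. The isomorphism $E_0/G_0\to E_0/\beta(G_2)$ induced by $\beta$ takes the image of $\calC$ to the image of $\beta\calC\beta^{-1}$. Hence $\pi_wx_G\in\calY$ and $b(\pi_wx_G)=b(|G_2|)$.

Finally, sum $a(|G_0|)\,b(|G_2|)$ over \emph{all} cyclic subgroups $G_0\subseteq E_0[P]$. At each $r$, the $r$-part of $G_0$ is trivial, one of two stable lines, or one of $r-1$ other lines. The sum is therefore
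\[
\prod_{r\in\calR}\big((1+2\alpha_r)+2\alpha_r(1+2\alpha_r)+(r-1)\alpha_r^2\big)=B.
\]
The terms for which $r$ divides $|G_0|$ make up a proportion at most $2\alpha_r+(r+3)\alpha_r^2$ of it. By \eqref{E:mean}, the weighted mean of $\log|G_0|$ is at most $\frac12\log M$. So the terms with $|G_0|\leq M$ contribute at least $B/2$.
\end{proof}

\subsection{Proof of Proposition~\ref{P:amplified}}

Let $\Lambda'$ be the sum of those $\delta_p'$, with $p\in\Sigma$, that are positive. Then
\[
\Lambda\leq\Lambda'+\log(2^\nu\ell^2P^2)=\Lambda'+O\big((\log\ell)^3\big).
\]
Apply Proposition~\ref{P:determinant} with the maps of Lemma~\ref{L:matching}, the weights $u\,a(x)$ on $\calX$ for some $u>0$, and the weights $b(y)$ on $\calY$. Using \eqref{E:squares}, \eqref{E:sums} and \eqref{E:heights}, we find that
\[
uB\Lambda'\ll u^2Ah+|Z|B\log\ell+\frac{M^2}{\mu}\big(u\sqrt A+|Z|\sqrt B\big)\big(u\sqrt A\,h+|Z|\sqrt B\log\ell\big).
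\]
Our assumption on $Z$ gives $|Z|M^2/\mu\ll\ell^{-1/4}$. Since also $\log\ell\ll h$,
\[
uB\Lambda'\ll u^2Ah+|Z|B\log\ell+u\sqrt{AB}\,h\,\ell^{-1/4}.
\]
Taking $u^2=|Z|B\log\ell/(Ah)$, we obtain
\[
\Lambda'\ll\sqrt{A/B}\,\Big(\sqrt{|Z|\,h\log\ell}+h\,\ell^{-1/4}\Big).
\]
The proposition now follows from \eqref{E:gain}, the factor $\sqrt{\log\ell}$ being absorbed by taking $c_2$ small enough. \qed

\section{Proof of Theorem~\ref{T:numerators}}\label{S:proof numerators}

Take $c_1=c_2/2$. We treat the two parts together. In part (ii), we put $j_0=1728$, $n=Q_E$ and $s=1$. In both parts $\log n\leq h+O(1)$. By enlarging $C_2$, we may therefore assume that $h$ is large and that $1\leq s\leq\eta^{-2}$.

In part (i), let $\Sigma$ be the set of primes dividing $n$, and let $Z$ be the union of the orbits $Z_p$ for $p\in\Sigma$. By Lemma~\ref{L:orbits},
\[
\frac{|Z|}\mu\leq\frac{2s(\ell+1)}{\ell(\ell-1)}\leq\frac{2s}{\ell-2}.
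\]
In part (ii), let $\Sigma$ be the set of primes $p\nmid6\ell$ dividing $Q_E$. If $\Sigma$ is empty, then $\log Q_E\leq\log(6\ell)\ll\log h$ and we are done. Otherwise let $Z=Z^*$. By Lemma~\ref{L:elliptic}, $Z$ contains $Z_p$ for all $p\in\Sigma$, and
\[
\frac{|Z|}\mu\leq\frac{\ell+3}{\ell(\ell-1)}\leq\frac1{\ell-4}.
\]
In both parts $|Z|\leq s(\ell+1)$, and Lemma~\ref{L:delta}(ii) gives $\log n\leq e\Lambda+O(\log\ell)$. By Proposition~\ref{P:known}(ii), we have $\log\ell\ll\log h\ll\eta h$. It thus suffices to show that
\begin{equation}\label{E:goal}
e\Lambda\leq\frac{|Z|}\mu\,h+O(\sqrt s\,\eta h).
\end{equation}

\noindent$\bullet$ Suppose that $\ell\leq h^{1/2}$. The error term in Proposition~\ref{P:direct} is then $O(\sqrt s\,h^{3/4}\sqrt{\log h})$, which gives \eqref{E:goal}.

\noindent$\bullet$ Suppose that $\ell>h^{1/2}$. Since $h$ is large, we have $\ell\geq C_4$ and $s\leq\eta^{-2}\leq h^{1/8}\leq\ell^{1/4}$. So $|Z|\leq2\ell^{5/4}$ and Proposition~\ref{P:amplified} applies. Proposition~\ref{P:known}(ii) gives $\sqrt{|Z|h}\ll\sqrt s\,h$. We also have $\log\ell/\log\log\ell\geq\frac12\log h/\log\log h$. Therefore
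\[
\Lambda\ll\sqrt s\,\eta h+h^{7/8}+(\log h)^3\ll\sqrt s\,\eta h,
\]
and \eqref{E:goal} holds again. \qed

\section{Proof of Theorem~\ref{T:bound}}\label{S:proof bound}

Write $\omega=\omega(E)$, choose $j_0\in\calJ$ attaining this minimum, and let $n$ be the absolute value of the numerator of $j_E-j_0$. Since $|j_E-j_0|\geq1$, we have $\log n=h(j_E-j_0)\geq h-O(1)$.

Suppose that $E$ has an exceptional prime $\ell>2\omega+1$. As $\ell$ is odd, we have $\ell-2\geq2\omega+1$. Theorem~\ref{T:numerators}(i) then gives
\[
1-O(1/h)\leq\frac{2\omega}{2\omega+1}+C_2\sqrt\omega\,\eta.
\]
Since $1/h\ll\eta$, this implies that $\eta^{-1}\ll t^{3/2}$, where $t=\omega+16$. So $\log h/\log\log h\ll(\log t)^2$, and hence
\[
\log h\ll(\log t)^2\log\log t.
\]
By Proposition~\ref{P:known}(ii), the same bound holds for $\log\ell$. For $C_1$ large enough, we have shown that an exceptional prime $\ell>2\omega+1$ can exist only if both $h\leq\Phi$ and $\ell\leq\Phi$.

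Enlarge $C_1$ so that $\Phi$ also exceeds $37$, $2\omega+1$, and the heights of the four $j$-invariants that occur in $\scrS$. A non-surjective prime that is not exceptional is at most $37$, and it is at most $13$ when $h(j_E)>\Phi$. Both parts of the theorem follow. \qed

\end{document}
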